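\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eT}{\varepsilon_T}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divr}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Ent}{Ent}

\title[Geometric rigidity at positive temperature]{Geometric rigidity for incompatible fields at positive temperature and an application to solid-solid phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that multiwell rigidity survives thermal fluctuations and thermally created dislocations. We consider the Gibbs measure on incompatible strain fields of a nonlinear, frame-indifferent lattice energy in three dimensions, with finitely many wells which may be rank-one connected. At small temperature $T$ the strain lies within $O(\sqrt T)$, in mean square, of a single matrix in a single well, uniformly in the volume. Clusters of dislocations and phase boundaries are rare, with tails of any prescribed polynomial order. As an application we obtain a first-order solid-solid phase transition.
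\end{abstract}

\maketitle

\section{Introduction}

The rigidity theorem of Friesecke, James and M\"uller \cite{FJM} turns local information on a deformation into global order: a gradient which is close to the rotations is close to one rotation. It has been extended to several wells, under an incompatibility condition \cite{CM} or a bound on second derivatives \cite{CC}, and to fields with dislocations \cite{MSZ,CG}. Almi, Reggiani and Solombrino \cite{ARS} treated both features together. For a finite union of wells $K$ and a cube $Q\subset\R^3$ of side $L$, their estimate reads
\begin{equation}\label{ARS}
\min_{F\in K}\Big(\frac1{L^3}\int_Q|\beta-F|^{\frac32}\Big)^{\frac23}
\le C\Big(\frac1{L^3}\int_Q\dist^{\frac32}(\beta,K)\Big)^{\frac23}
+C\,\frac{|\divr\beta|(Q)+|\curl\beta|(Q)}{L^2}.
\end{equation}
They used the planar version to show that, in a regime with few dislocations, a crystal selects one well and one orientation.

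At positive temperature dislocations have positive density, and the last term in \eqref{ARS} is of order $L$. A bound on the energy cannot replace it. A twin boundary or a grain boundary across the sample costs $O(L^2)$, which is invisible next to the thermal energy $TL^3$. Whether the crystal still selects one well and one orientation is therefore a question on free energies, at surface precision, in the presence of a continuous symmetry.

This question has been studied for a single well. Merkl and Rolles \cite{MR} proved orientational order without defects. Heydenreich, Merkl and Rolles \cite{HMR} brought in the estimate of \cite{FJM} and allowed isolated vacancies. Aumann \cite{Aum} allowed dislocations by means of a rigidity estimate for incompatible fields. His penalization of defects has to grow like $L^2$, and he singled out this lack of uniformity as the main limitation. Uniform results with dislocations are due to Bauerschmidt, Conache, Heydenreich, Merkl and Rolles \cite{BCHMR} and to Giuliani and Theil \cite{GT}. They concern quadratic energies, invariant only under linearized rotations, for which elastic waves and dislocations decouple exactly. Nonlinear energies without dislocations are treated by renormalization in \cite{ABKM}.

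We obtain a uniform result for nonlinear, frame-indifferent energies with dislocations and any finite number of wells. The main example is the lattice counterpart of the energy of \cite{ARS},
\begin{equation}\label{example}
\mathcal H(\beta)=\sum_{x\in\Lambda}W(\beta(x))+\eta^2|\divr\beta(x)|^2+\eta^2|\curl\beta(x)|^2,
\qquad\Lambda=(\Z/L\Z)^3,
\end{equation}
with any fixed $\eta>0$. Dislocation networks of arbitrary size and shape are admitted, with no diluteness assumption. In Theorem \ref{main} we show that the Gibbs measure satisfies, for small $T$ and all $L\ge1/T$,
\begin{equation}\label{intromain}
\E\Big[\min_{F\in K}\frac1{L^3}\sum_{x\in\Lambda}|\beta(x)-F|^2\Big]\le CT,
\qquad \max_{x,z\in\Lambda}\E|\beta(x)-\beta(z)|^2\le CT.
\end{equation}
Thus no divergence or curl term is needed for a field in thermal equilibrium. The measure is invariant under $SO(3)$, so \eqref{intromain} is long-range order for a non-abelian symmetry. No symmetry or incompatibility between the wells is assumed. In Theorem \ref{transition} we deduce that, when one well is lowered, its volume fraction jumps from almost zero to almost one.

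The proof has three parts. In Section \ref{s3} we remove isolated defects scale by scale, without changing the partition function, at the price of a small smooth perturbation of the energy. A defect is removed only if the field around it is typical. In Section \ref{s4} we bound the free energy of a crystal with arbitrary prescribed defects. We rotate the fluctuations back by the local orientation of the mean strain, and compare the result with a pure phase through a transport inequality. The error is proportional to the number of defect sites, and not to the volume. In Section \ref{s5} we show that a defect pays a fixed small factor at each scale at which it is isolated and survives. These factors beat the entropy of all the remaining configurations.

Several tools are borrowed. Convexification by a null Lagrangian comes from \cite{CDKM}, and is also used in \cite{ABKM}. Truncated weights and stable phases follow Zahradn\'ik's form of Pirogov--Sinai theory \cite{Zah}. The multiscale counting is in the spirit of \cite{FS,Gacs}, and the final gap argument is that of \cite{KS}.

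\subsection*{Outlook} As in \cite{MSZ,ARS}, the strain lives on a fixed reference configuration, so the particle systems of \cite{Aum} are not covered. Unlike those papers, we let the lattice of Burgers vectors rotate with each network, which makes the model exactly frame-indifferent. Dimension three is essential to our argument. It does not settle the planar question raised in \cite{GT}.

\section{Notations and Preliminaries}

\subsection{Notations}
On $\Lambda$ we use the sup-distance $|x-z|$, with closed cubes $Q(x,r)$. Connectedness refers to steps of length one. A \emph{strain} is a map $\beta\colon\Lambda\to\R^{3\times3}$, whose column $\beta_j(x)$ sits on the edge $(x,x+e_j)$. We set $\nabla_jy(x)=y(x+e_j)-y(x)$ and $\curl\beta=(\nabla_l\beta_j-\nabla_j\beta_l)_{l<j}$. The divergence is taken with backward differences, and $\bar y$ is the average of $y$. The \emph{cell} of $\beta$ at $x$ is
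\[
[\beta]_x:=(\beta(x+z))_{z\in\{0,1\}^3}\in\M:=(\R^{3\times3})^8 .
\]
Matrices are identified with constant elements of $\M$. Rotations act from the left, and \emph{invariant} refers to this action. The wells $K_i=SO(3)U_i$, $i=1,\dots,\ell$, are disjoint, $\det U_i>0$, and $K=\bigcup_iK_i$.

Constants $c,C>0$ never depend on $T$, on $L$, or on the scales and defects considered below. We write $\eT$ for quantities which tend to zero with $T$, with the same uniformity. The temperature is always assumed small.

\subsection{The model}
Let $V\colon\M\to[0,\infty]$ be an invariant Borel function such that
\begin{equation}\label{V}
V=0\text{ on }K,\qquad V\text{ is }C^2\text{ near }K,\qquad V\ge c\dist^2(\cdot,K),
\end{equation}
and let $\mathcal H(\beta)=\sum_xV([\beta]_x)$. This includes \eqref{example} whenever $W$ has the same properties on $\R^{3\times3}$. Indeed $\sum|\divr\beta|^2+|\curl\beta|^2=\sum|\nabla\beta|^2$, and this sum can be distributed over the twelve edges of each cell.

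Fix a discrete subgroup $\mathbb S\subset\R^3$ of Burgers vectors. A \emph{network} is a nonzero field with connected support which is the curl of a strain with columns in $\mathbb S$. The admissible dislocation densities are $q=\sum_aR_aq_a$, where the $q_a$ are networks whose supports have mutual distance at least two, and $R_a\in SO(3)$. We take the counting measure on the family $\{q_a\}$, which may be empty, and the normalized Haar measure on each $R_a$. Given $q$, the strains with $\curl\beta=q$ are
\begin{equation}\label{fibre}
\beta=\beta^q+F+\nabla y,\qquad F\in\R^{3\times3},\quad y\colon\Lambda\to\R^3,
\end{equation}
where $\beta^q$ is any one of them with zero average. We set $y(0)=0$ and take $dF\prod_{x\ne0}dy(x)$. This defines an invariant measure $d\beta$ on the \emph{admissible} strains.

Let $\mathcal N_i\subset\M$ be the $\delta_0$-neighbourhood of $K_i$. We fix $\delta_0$ so small that these sets are disjoint, that adjacent cells cannot lie in different ones, that $[\beta]_x\in\mathcal N_i$ forces $\curl\beta(x)=0$ for admissible $\beta$, and that $V_i=V$ on $\mathcal N_i$ in Lemma \ref{convex} below. Let $n_i(\beta)$ be the number of cells in $\mathcal N_i$. The \emph{defect set}
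\[
\mathcal D(\beta):=\{x:[\beta]_x\notin\textstyle\bigcup_i\mathcal N_i\}
\]
contains the dislocations and separates the phases. The Gibbs measure is
\[
\mathbb P(d\beta):=Z^{-1}\exp\big(-\mathcal H(\beta)/T+h\,n_1(\beta)\big)\,d\beta,\qquad|h|\le h_0,
\]
with $h_0$ fixed and arbitrary. The parameter $h$ lowers the first well by $hT$. We put $h_1=h$ and $h_i=0$ for $i>1$.

\subsection{Preliminaries}
The following is \cite[Theorem 3.1]{FJM}, applied to a piecewise affine interpolation.

\begin{thm}\label{FJM}
Let $A\subset\Z^3$ be a cube or an annulus $\{2s\le|z|\le8s\}$, let $m$ be curl-free near $A$, and let $F$ be close to $K$. There is $R\in SO(3)$ with
$\sum_{A}|m(x)-RF|^2\le C\sum_{A}\dist^2([m]_x,SO(3)F)$.
\end{thm}

We write $\Ent$ for the relative entropy. For the next statement see \cite{BL,CE}.

\begin{thm}\label{logconcave}
Let $P\propto e^{-\Phi}$ be a probability measure on a Euclidean space, with $D^2\Phi\ge c$. Then $\mathrm{Var}_Pf\le C\E_P|Df|^2$, and $P(f\ge\E_Pf+t)\le e^{-ct^2/2}$ if $f$ is $1$-Lipschitz. Every probability measure $P'$ has a coupling $(\omega,\omega')$ with $P$ such that
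\[
\E\big[\Phi(\omega')-\Phi(\omega)-D\Phi(\omega)(\omega'-\omega)\big]\le\Ent(P'|P).
\]
\end{thm}

Let $\mathsf S(P)=-\E_P\log(\text{density})$ be the entropy with respect to a product measure. It is subadditive. If $\mu$ is the law of a translation invariant field on $\Lambda$, Shearer's inequality \cite{CGFS}, applied to the translates of $A\subset\Lambda$, gives
\begin{equation}\label{shearer}
\mathsf S(\mu|_A)\ge|A|L^{-3}\,\mathsf S(\mu).
\end{equation}

We need three elementary facts. First, the Green function of the three-dimensional torus is bounded, so
\begin{equation}\label{sobolev}
\max|y|^2\le C\Big(\sum|\nabla y|^2+|\bar y|^2\Big).
\end{equation}
Second, a curl $q$ supported in $Q(x,s)$, with $s<L/5$, can be written as
\begin{equation}\label{slip}
q=\curl\zeta^q,\qquad\mathrm{supp}\,\zeta^q\subset Q(x,s+1),\qquad|\zeta^q|\le C\textstyle\sum|q|,\qquad\zeta^{Rq}=R\zeta^q .
\end{equation}
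To see this, sum $q$ along vertical lines from below. Above the cube the result is the gradient of a compactly supported function $\phi(x_1,x_2)$. Subtract the gradient of $\phi$ times the indicator of that half-space.

Third, define the discrete determinant
\[
\Det[\beta]_x:=\frac16\sum_{i,j,l}\epsilon_{ijl}\det\big(\beta_i(x),\beta_j(x+e_i),\beta_l(x+e_i+e_j)\big).
\]
It is invariant and equals $\det$ on constants. If $\nabla\psi$ vanishes on every unit cube with a face on which $\curl\beta\ne0$, then
\begin{equation}\label{null}
t\mapsto\sum_x\Det[\beta+t\nabla\psi]_x\quad\text{is affine.}
\end{equation}
Indeed, $\Det$ is a combination of cup products of the three rows. Sum by parts a term which contains $\nabla\psi$ at least twice. By the Leibniz rule, what remains contains $\nabla\psi$ and $\curl\beta$ on the same cube, and so vanishes.

The next lemma adapts a construction of \cite{CDKM} and is proved in the Appendix.

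\begin{lem}\label{convex}
There are $\alpha>0$ and invariant functions $V_i\in C^2(\M)$ such that $V_i=V$ near $K_i$,
\[
V_i\ge c\big(\dist^2(\cdot,K_i)+\dist^4(\cdot,K_i)\big),\qquad D^2(V_i+\alpha\Det)(b)\ge c(1+|b|^2),
\]
and $D^2V_i$ is the sum of a quadratic polynomial and a bounded uniformly continuous function.
\end{lem}

\section{Removal of Isolated Defects}\label{s3}

Fix an exponent $\nu\ge50$ and $r\in[0,\infty]$. All estimates are uniform in $r$.

\subsection{Labels}
We introduce labels $p\colon\Lambda\to\{0,\pm1,\dots,\pm\ell\}$, with $p=0$ on the support of $\curl\beta$, and the weights
\[
\varrho_i:=e^{h_i-V_i/T},\qquad\varrho_{-i}:=-\varrho_i\one_{\M\setminus\mathcal N_i},\qquad\varrho_0:=e^{-V/T}\one_{\M\setminus\bigcup_i\mathcal N_i}.
\]
With $\Gamma$ running over the connected components of $\{p=0\}$, set
\[
Y_r:=\sum_{\diam\Gamma\ge r}\ \sum_{x\in\Gamma}\big(1+|[\beta]_x|^2\big),\qquad
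\rho_0:=e^{Y_r}\prod_x\varrho_{p(x)}([\beta]_x).
\]
After summing over the signs of the labels, only $\{p=0\}=\mathcal D(\beta)$ contributes. So $Y_r$ can also be read as a function of $\beta$, and the integral of $\rho_0$ over $(\beta,p)$ is $Z\,\E e^{Y_r}$.

Let $D=D(p)$ be the set of $x$ such that $p$ is not a positive constant on $Q(x,1)$. Adjacent cells share a site, so $V_i([\beta]_x)+V_j([\beta]_z)\ge c$ if $|x-z|=1$ and $i\ne j$. Hence
\begin{equation}\label{peierls}
|\rho_0|\le\exp\Big(-\frac cT\sum_{x\in D}\big(1+|[\beta]_x|^2\big)+\sum_{x\notin D}\Big(h_{p(x)}-\frac1TV_{p(x)}([\beta]_x)\Big)\Big).
\end{equation}

\subsection{The construction}
Let $s_k=1000^k\lceil1/T\rceil$, and let $k_*$ be the first $k\ge0$ with $1000s_k\ge L$. We add independent standard Gaussian \emph{markers} $\xi_k(x)$, for $k<k_*$ and $x\in\Lambda$, with law $\gamma$. They will keep simultaneous removals apart without breaking translation invariance. Fix a smooth $\chi\colon\R\to[0,1]$, equal to one on $[-1,1]$ and supported in $[-2,2]$.

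We construct densities $\rho_k$, $k\le k_*$, depending on $\beta$, $p$ and the markers of levels below $k$. Each is $e^{Y_r}$ times a translation covariant product of invariant factors. The factors attached to a site $z$ depend only on the variables in $Q(z,s_k/10)$. Suppose that $\rho_k$ is given, with $k<k_*$, and write $s=s_k$.

Call $x\in D$ an \emph{anchor} if it is lexicographically first in $D\cap Q(x,2s)$. Consider the events
\[
\mathcal C_x:=\{D\cap Q(x,7s)=\emptyset\},\qquad
\mathcal I_x:=\{x\text{ is an anchor},\ D\cap Q(x,7s)\subset Q(x,s)\}.
\]
On either event $p$ equals a constant $i>0$ on $Q(x,7s)\setminus Q(x,s)$. Moreover $\beta=\nabla y+\zeta^q$ on $Q(x,7s)$, where $q$ is the part of the curl in $Q(x,s)$.

Fix $y$ and the markers on the shell $S_x=\{4s<|z-x|\le6s\}$. Take the product of the factors of $\rho_k$ attached to $Q(x,5s)$, including the contribution to $e^{Y_r}$ of the components in this cube. Integrate it over $y$ and the markers in $Q(x,4s)$, and over the inner labels and networks. Let $Z^0$ be the contribution of $\mathcal C_x$, let $Z^1$ be that of $\mathcal I_x$, and let $Z^+$ be the latter with the absolute value of the integrand. The ratios
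\[
\Theta_x:=Z^1/Z^0,\qquad\Theta_x^+:=Z^+/Z^0
\]
are invariant functions of $i$ and of $(\beta,\xi_0,\dots,\xi_{k-1})$ on the edges and sites of $S_x$.

Let $\sigma(t)$ be the multiple of $\chi(2s^4t)$ with Gaussian mean one. With an exponent $N$ to be fixed in Lemma \ref{small}, define
\begin{align*}
a_x&:=\chi(s^N\Theta_x^+)\ \chi\Big(s^{-6}\sum_{S_x}|\beta|^2\Big)\prod_{0<|z-x|\le20s}\big(1-\chi(s^4\xi_k(z))\big),\\
b_x&:=a_x\big(\sigma(\xi_k(x))\,\Theta_x\one_{\mathcal C_x}-\one_{\mathcal I_x}\big),\\
\rho_{k+1}&:=\rho_k\prod_{x\text{ anchor}}\sigma(\xi_k(x))\ \prod_{x\in\Lambda}(1+b_x).
\end{align*}
The factor $1+b_x$ equals $1-a_x\in[0,1]$ on $\mathcal I_x$. On $\mathcal C_x$, in phase $i$, we write it as $\exp(w^i_{k,x})$. We extend $w^i_{k,x}$ to all strains by projecting orthogonally onto gradients on $S_x$.

\begin{lem}\label{small}
There is an absolute constant $C_0$ such that, for $N=\nu+C_0$, we have $\|w^i_{k,x}\|_{C^2}\le s_k^{-\nu}$ as a function of $(\beta,\xi)$.
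\end{lem}

\begin{proof}
We argue by induction on $k$. All exponents below are absolute, since $s\ge1/T$ absorbs the constants. On the support of the second cutoff we can normalize $|y|\le s^5$ on $S_x$. Restricting the integral to $|y|\le1$ gives $Z^0\ge\exp(-s^{C_1})$.

We have $|\varrho_p(b)|\le e^{(C-c|b|^2)/T}$, also when $e^{Y_r}$ is included. The product of the other factors is at most $\exp(s^4)$. So, for $C_2$ large, the region where $|y|>s^{C_2}$ somewhere in $\{3s\le|z-x|\le4s\}$ contributes at most $e^{-s}Z^0$ to $Z^0$ and $Z^+$. This remains true after multiplying the integrand by the polynomials which arise from two differentiations.

The shell variables enter only through factors $\varrho_i([\nabla y]_z)$ and $\exp(w^i_{j,z})$, $j<k$, with $|z-x|\ge3s$. Hence the derivatives up to order two of $Z^0$ are at most $s^{C_3}Z^0$. Those of $Z^1$ and $Z^+$ are at most $s^{C_3}Z^++e^{-s}Z^0$. Since $Z^+\le2s^{-N}Z^0$ on the support of $a_x$, the $C^2$ norm of $a_x\sigma\Theta_x$ is at most $s^{C_4-N}$. Take $C_0=C_4+1$.
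\end{proof}

\begin{lem}\label{mass}
The integral of $\rho_k$ over $(\beta,p,\xi)$ equals $Z\,\E e^{Y_r}$ for every $k$.
\end{lem}

\begin{proof}
The factors $\sigma$ integrate to one. Expand $\prod_x(1+b_x)$. In a nonzero term containing $b_x$ we have $\sigma(\xi_k(x))\ne0$, both on $\mathcal C_x$ and on $\mathcal I_x$. This forces $a_z=0$ for $0<|z-x|\le20s$. So the other factors $b_z$ of that term have $|z-x|>20s$.

Keep $\xi_k$ fixed and perform the integration which defines $Z^0$ and $Z^1$ at $x$. It affects neither these $b_z$ nor the anchors outside $Q(x,7s)$. On $\mathcal I_x$ the only anchor in that cube is $x$. The result is a multiple of $a_x\sigma(\xi_k(x))(\Theta_xZ^0-Z^1)=0$.
\end{proof}

\section{Free Energy Estimates for Incompatible Fields}\label{s4}

From now on we drop the condition $y(0)=0$ and insert the factor $e^{-|\bar y|^2/2T}$. This multiplies all integrals by $(2\pi T)^{3/2}$ and does not change the law of $\beta$. We use the norm
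\begin{equation}\label{norm}
\|(y,\xi)\|^2:=\frac1T\Big(\sum|\nabla y|^2+|\bar y|^2\Big)+\sum|\xi|^2 .
\end{equation}

\subsection{The pure phases}
Define
\[
H_{k,i}(\beta,\xi):=\sum_x\Big(\frac{V_i([\beta]_x)}T-\sum_{j<k}w^i_{j,x}\Big),\qquad
Z_{k,i}(F):=\int e^{-H_{k,i}(F+\nabla y,\xi)-|\bar y|^2/2T}\,dy\,d\gamma .
\]
By \eqref{null} and Lemma \ref{convex}, the map $y\mapsto\sum_xV_i([F+\nabla y]_x)$ is uniformly convex in $\nabla y$. It is stationary at $y=0$. Integrating along a spanning tree for the upper bound, and over $|y|\le\sqrt T$ for the lower bound, we get
\begin{equation}\label{rough}
Z_{k,i}(F)\le(CT)^{3L^3/2}e^{-L^3V_i(F)/T},\qquad Z_{k,i}(U_i)\ge(cT)^{3L^3/2}.
\end{equation}
So $Z_{k,i}$ has a maximizer $F_{k,i}$ with $|F_{k,i}-U_i|\le C\sqrt T$. Write $Z_{k,i}(F_{k,i})=e^{-g_{k,i}L^3}$, and let $\mu_{k,i}$ be the corresponding probability measure. It is translation invariant, and $y$ has mean zero under it. By \eqref{rough} and Lemma \ref{small},
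\begin{equation}\label{g}
\big|g_{k,i}+\tfrac32\log T\big|\le C_*,\qquad|g_{k,i}-g_{j,i}|\le2s_j^{-\nu}\quad(j\le k),
\end{equation}
where $C_*$ depends only on $V$. Jensen's inequality on the ball $|F-F_{k,i}|\le T/L^3$ gives
\begin{equation}\label{lower}
\int Z_{k,i}(F)\,dF\ge c\,(T/L^3)^9e^{-g_{k,i}L^3}.
\end{equation}

\subsection{Prescribed defects}
Fix $k$, the labels $p$, and $q,F$ in \eqref{fibre}. The set $D$ may be empty. Put
\[
H^p:=\frac1T\sum_{x\notin D}V_{p(x)}([\beta]_x)-\sum_{j<k}\ \sum_{\dist(x,D)>100s_j}w^{p(x)}_{j,x}.
\]
Freeze $\beta$ on all edges which enter a cell $[\beta]_x$ with $x\in D$. The free variables are the markers and the value of $y$ at one vertex in each component of the frozen graph, isolated vertices included. Let $\mathcal Z$ be the integral of $e^{-H^p-|\bar y|^2/2T}$ over these variables, and let $P$ be the normalized measure.

By \eqref{null} and Lemmas \ref{convex} and \ref{small}, Theorem \ref{logconcave} applies to $P$ and to $\mu_{k,i}$ with the norm \eqref{norm}. In view of \eqref{sobolev}, both measures satisfy
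\begin{equation}\label{moments}
\|y(x)-\E y(x)\|_{L^t}\le C_t\sqrt T\qquad\text{for all }x\in\Lambda,\ t<\infty .
\end{equation}

An \emph{observable} on an annulus $\mathcal A_{j,x}=\{2s_j\le|z-x|\le8s_j\}$ is an invariant function $X\ge0$ of the gradient field $\beta$ and of the markers in the annulus, which is $1$-Lipschitz for the norm $(T^{-1}\sum|\beta|^2+\sum|\xi|^2)^{1/2}$.

\begin{prop}\label{stability}
There is a number $\Sigma\ge\frac cT\sum_{x\notin D}(|\E_P\beta(x)|-C)_+^2$ such that
\begin{equation}\label{stab1}
\log\mathcal Z\le-\sum_{x\notin D}g_{k,p(x)}+C+\frac{\eT}T|D|-\Sigma .
\end{equation}
Moreover, let $X_a$ be observables on annuli at distance more than $10$ from $D$, which cover each site at most $n$ times. If $i_a$ is the label on the annulus of $X_a$, then
\begin{equation}\label{stab2}
\sum_a\E_PX_a^2\le2\sum_a\E_{\mu_{k,i_a}}X_a^2+Cn\Sigma .
\end{equation}
\end{prop}

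\begin{proof}
\textbf{Step 1.} \textit{Local frames.}
Let $m=\E_P\beta$ and $\psi=y-\E_Py$, so that $\beta=m+\nabla\psi$. Set
\[
\Omega_i:=\{x\notin D:p(x)=i\},\qquad A_i:=\{x\in\Omega_i:\dist(x,D)>5\}.
\]
We treat one phase at a time, and write $\Omega,A,H,\mu,g,F^*$ for $\Omega_i,A_i,H_{k,i},\mu_{k,i},g_{k,i},F_{k,i}$. For $x\in\Omega$ choose $R_x\in SO(3)$ minimizing $d_x:=|[m]_x-R_xF^*|$, and put
\[
\mathcal E:=\sum_\Omega(d_x^2+d_x^4),\qquad u(x):=R_x^Tm(x)-F^*,\qquad B_x(z):=R_x^TR_z-I .
\]
Then $|u(x)|\le d_x$, and $|B_x(z)|\le C(d_x+d_z)$ for adjacent sites.

Define $(\tilde y,\tilde\xi)$ to be $(R^T\psi,\xi)$ on $A$, and an independent sample of $\mu$ on $\Lambda\setminus A$. Let $\tilde P$ be its law, and set $\tilde\beta=F^*+\nabla\tilde y$ and $\mathcal W=T\Ent(\tilde P|\mu)$. The field $\tilde y$ has mean zero and satisfies \eqref{moments}. Theorem \ref{logconcave} couples it with a sample $(y',\xi')$ of $\mu$ so that
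\begin{equation}\label{coupling}
\E\|(\tilde y-y',\tilde\xi-\xi')\|^2\le C\mathcal W/T .
\end{equation}

The \emph{bulk terms} $\Phi_t$ are the functions $V_i([\,\cdot\,]_x)$ with $\dist(x,D)>10$ and $-Tw^i_{j,x}$ with $\dist(x,D)>100s_j$, where $x=x_t\in\Omega$. Each depends on a cube $Q_t\subset A$ centred at $x_t$, of radius $2$ or $20s_j$. Put $\delta_t=\sum_{Q_t}d_z$. On $Q_t$ we have
\[
R_{x_t}^T\beta=\tilde\beta+u_t+v_t,\qquad
u_t:=R_{x_t}^Tm-F^*=u+B_{x_t}F^*+B_{x_t}u,\qquad v_t:=\nabla(B_{x_t}\tilde y).
\]
At each site $|u_t|\le C\delta_t$, and $v_t$ is $O(\sqrt T\min\{1,\delta_t\})$ in every moment. We claim that
\begin{equation}\label{claim}
\sum_t\E\big[\Phi_t(\tilde\beta+u_t+v_t)-\Phi_t(\tilde\beta)\big]
\ge c\sum_{x\in\Omega,\ \dist(x,D)>10}(d_x^2+d_x^4)-\eT(\mathcal E+\mathcal W+|D|).
\end{equation}

\textbf{Step 2.} \textit{The claim implies \eqref{stab1}.}
Entropies refer to $dy\,d\gamma$. By \eqref{moments} each single variable has nonpositive entropy, so
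\[
\log\mathcal Z\le\mathsf S(P)-\E_PH^p\le\sum_i\mathsf S(P|_{A_i})-\E_PH^p .
\]
Translations and rotations preserve the entropy. Thus \eqref{shearer} gives
$\mathsf S(\tilde P)\ge\mathsf S(P|_A)+|\Lambda\setminus A|L^{-3}\mathsf S(\mu)$. Writing out $\Ent(\tilde P|\mu)$ and $\mathsf S(\mu)$, we obtain
\[
\mathsf S(P|_A)\le-g|A|-\frac{\mathcal W}T+\E_{\tilde P}H-\frac{|\Lambda\setminus A|}{L^3}\E_\mu H+C .
\]
In the difference of the two expectations, the terms of $H$ which are far from $D$ and lie in another phase cancel exactly. The terms near $D$ contribute $O(|D|)$, by Lemma \ref{small} and because $\E V_i\le CT$ under both measures. What remains is $T^{-1}\sum_t\E\Phi_t(\tilde\beta)$.

In $H^p$, invariance gives $\Phi_t(\beta)=\Phi_t(\tilde\beta+u_t+v_t)$. The other terms satisfy $\E_PV_i([\beta]_x)\ge c(d_x^2+d_x^4)-CT$. Replacing $g|A|$ by $g|\Omega|$ costs $C|D||\log T|$. Hence \eqref{claim} yields \eqref{stab1}, where $\Sigma$ is the sum over the phases of $c(\mathcal E+\mathcal W)/T$.

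In Steps 3--5 we write the estimates for the terms $V_i$. For a term $-Tw^i_{j,x}$ the first two derivatives are at most $Ts_j^{-\nu}$, while sums over $Q_t$ and overlaps cost at most $Cs_j^{20}$. So the same error bounds hold, and they are summable in $j$.

\textbf{Step 3.} \textit{Terms of second order.}
Let $\tau_t=D\Phi_t(\tilde\beta)$ be the derivative with respect to the strain. Write the Taylor remainder
$\Phi_t(\tilde\beta+u_t+v_t)-\Phi_t(\tilde\beta)-\tau_t\cdot(u_t+v_t)$
as an integral of $D^2V_i$, and replace $\tilde\beta$ by $U_i$ and $v_t$ by zero. By \eqref{moments} and the last assertion of Lemma \ref{convex}, the expectation changes by at most $\eT(\delta_t^2+\delta_t^4)$. The new remainder is $V_i(U_i+[u_t]_x)$, with $x=x_t$.

Now $|[u_t]_x|=d_x$. If $RU_i$ is the point of $K_i$ closest to $U_i+[u_t]_x$, then $|R-I|\le Cd_x$. The minimality of $R_x$ gives
\[
d_x\le|F^*+[u_t]_x-RF^*|\le\dist(U_i+[u_t]_x,K_i)+C\sqrt T\,d_x .
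\]
So the new remainder is at least $c(d_x^2+d_x^4)$. It remains to bound $\sum_t\E[\tau_t\cdot(u_t+v_t)]$.

\textbf{Step 4.} \textit{Replacing $\tilde P$ by $\mu$.}
Define $\tau_t',v_t'$ like $\tau_t,v_t$, with $(y',\xi')$ in place of $(\tilde y,\tilde\xi)$. The linear part $D^2V_i(U_i)[\nabla(\tilde y-y')]_x$ of $\tau_t-\tau_t'$ has mean zero. The rest is bounded by $|[\nabla(\tilde y-y')]_x|$ times a variable with $L^2$ norm $\eT$. Using also the bound on $v_t$ and \eqref{coupling}, we get
\[
\Big|\sum_t\E\big[(\tau_t-\tau_t')\cdot(u_t+v_t)\big]\Big|\le\eT\sqrt{\mathcal E\mathcal W}.
\]
Next, $\sum_t\tau_t'\cdot(v_t-v_t')=\Psi(\tilde y-y')$ for the random linear functional
$\Psi(\phi)=\sum_t\tau_t'\cdot\nabla(B_{x_t}\phi)$.
Let $\|\cdot\|_*$ be the Hilbert norm dual to $(\sum|\nabla\phi|^2+|\bar\phi|^2)^{1/2}$. By \eqref{sobolev}, the derivative of $\Psi$ with respect to one edge or marker variable has norm at most $C\sum\delta_t|D\tau_t'|$, the sum running over the terms which contain that variable. The variance inequality for $\mu$, applied to the coordinates of $\Psi$ in an orthonormal basis, gives $\E\|\Psi-\E\Psi\|_*^2\le CT\mathcal E$. Since $\tilde y-y'$ has mean zero,
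\[
|\E\Psi(\tilde y-y')|=|\E(\Psi-\E\Psi)(\tilde y-y')|\le C\sqrt{T\mathcal E\mathcal W}.
\]

\textbf{Step 5.} \textit{The sum $\sum_t\E[\tau_t'\cdot(u_t+v_t')]$.}
We have $|\E\tau_t'|\le C\sqrt T$, so the part $B_{x_t}u$ of $u_t$ contributes at most $C\sqrt T\mathcal E$.

Consider the part $u$. Since $F^*$ maximizes $Z_{k,i}$ and $\mu$ is translation invariant, the mean stress $\E_\mu[\partial H/\partial\beta(z)]$ vanishes at every $z$. So the coefficient of $u(z)$ is minus the mean stress of the terms near $D$. These coefficients are at most $C\sqrt T$, and their absolute values sum to at most $C\sqrt T|D|$. This part contributes at most $C\sqrt T(\mathcal E+|D|)$.

The remaining parts $B_{x_t}F^*$ and $v_t'$ give a linear combination of the sums $\sum_tB_{x_t}(x_t+z)$ over offsets $z$, with coefficients $O(\sqrt T)$. Here we use translation invariance again. Put $G_l(x)=B_x(x+e_l)$. Up to a quadratic error, $B_x(x+z)$ is a sum of matrices $G_l$ and $G_l^T$ along a path. It is therefore enough to prove
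\begin{equation}\label{nye}
|\bar G_l|\le C(\mathcal E+|D|),\qquad\bar G_l:=\sum_{x\in A}G_l(x).
\end{equation}
This is a form of Nye's relation between lattice curvature and dislocation density. Inserting $m=R(F^*+u)$ in $\curl m=0$, we find on $A$
\[
G_l(x)F^*_j-G_j(x)F^*_l=-(\curl u)_{lj}(x)+O\Big(\sum_{Q(x,1)}d_z^2\Big).
\]
The sum of $\curl u$ over $A$ reduces to boundary terms, bounded by $C(\mathcal E+|D|)$. Also $G_l+G_l^T=-G_l^TG_l$. Thus, up to errors $C(\mathcal E+|D|)$, the tensor $\bar G_lF_j^*\cdot F^*_{j'}$ is symmetric in $l,j$ and antisymmetric in $j,j'$. A tensor with both symmetries vanishes. This proves \eqref{nye}, and hence \eqref{claim}.

\textbf{Step 6.} \textit{Proof of \eqref{stab2}.}
On an annulus $\mathcal A\subset A$, Theorem \ref{FJM} gives a rotation $\bar R$ with
$\sum_{\mathcal A}(|m-\bar RF^*|^2+|R_z-\bar R|^2)\le C\sum_{\mathcal A}d_z^2$. There
\[
\bar R^T\beta-(F^*+\nabla y')=(\bar R^Tm-F^*)+\nabla\big((\bar R^TR-I)\tilde y\big)+\nabla(\tilde y-y').
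\]
Use the invariance and the Lipschitz bound of $X_a$, then \eqref{moments} and \eqref{coupling}, and sum over the annuli.
\end{proof}

\subsection{Atypical surroundings}
Fix a level $j<k_*$, a phase $i$ and a site $x$, and write $s=s_j$. Apart from the markers $\xi_j$, the only obstruction to removing a defect at $x$ is the event
\[
\mathcal B_{j,x}:=\{\Theta^+_x>s^{-N}\}\cup\Big\{\sum_{S_x}|\beta|^2>s^6\Big\}.
\]
Resample $y$ and $\xi_0,\dots,\xi_{j-1}$ on $M=\{3s<|z-x|\le7s\}$ with density proportional to $e^{-H_{j,i}}$. Let $\pi_{j,x}$ be the resulting probability of $\mathcal B_{j,x}$. It is an invariant function of the field on $\mathcal A_{j,x}$.

\begin{lem}\label{typical}
Assume that
\begin{equation}\label{odds}
\E_{\mu_{j,i}}\Theta_x^+\le s_j^{-N-2}.
\end{equation}
Then there is an observable $X$ on $\mathcal A_{j,x}$ with $\E_{\mu_{k,i}}X^2\le C$ for all $k\ge j$, and such that $\pi_{j,x}\le\eT$ on $\{X<\lambda\}$ for each fixed $\lambda$.
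\end{lem}

\begin{proof}
Let $P^\omega$ be the resampling law given the field $\omega$ on the annulus. Markov's inequality gives $\mu_{j,i}(\mathcal B_{j,x})\le2s^{-2}$. Concentration gives $\E_{\mu_{j,i}}\max_z|[\beta]_z|^2\le C(1+T\log s)$, where $z$ runs over the cells which involve $M$. So, for $C'$ large, the invariant set
\[
\mathcal T:=\Big\{\omega:\ \pi_{j,x}(\omega)\le1/s,\quad\max_z\E_{P^\omega}|[\beta]_z|^2\le C'(1+T\log s)\Big\}
\]
has probability at least $1/2$. Let $X$ be the distance from $\mathcal T$. By concentration, $\E_{\mu_{j,i}}X^2\le C$.

For $k>j$, apply Proposition \ref{stability} at level $j$ with $p\equiv i$ and $F=F_{k,i}$. Since $|H_{k,i}-H_{j,i}|\le2L^3s^{-\nu}$, we have $\Sigma\le C+4L^3s^{-\nu}$ and $\Ent(\mu_{k,i}|P)\le4L^3s^{-\nu}$. Use \eqref{stab2} for all $L^3$ translates of $X$, with $n\le Cs^3\le CL^3$. Translation invariance gives $\E_PX^2\le C$. The coupling of Theorem \ref{logconcave}, summed over translates in the same way, gives $\E_{\mu_{k,i}}X^2\le C$.

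Now let $\omega'=(\nabla y',\xi')$ be within distance $\lambda$ of $\omega=(\nabla y,\xi)\in\mathcal T$. Normalize $y'-y$ to have zero average on the annulus. By a cutoff and Poincar\'e's inequality, there is a shift $v$ of norm at most $C\lambda$ which equals $(y'-y,\xi'-\xi)$ outside $M$, vanishes on $S_x$, and does not move the markers in $M$.

Let $P'$ be $P^{\omega'}$ translated by $-v$. Then $P'(\mathcal B_{j,x})=\pi_{j,x}(\omega')$, and $dP'/dP^\omega\propto e^{-Y}$ with $Y=H_{j,i}(\cdot+v)-H_{j,i}$. Hence
\[
\Xi:=\Ent(P'|P^\omega)+\Ent(P^\omega|P')=\E_{P^\omega}Y-\E_{P'}Y .
\]
Theorem \ref{logconcave} and Lemma \ref{convex} provide coupled samples $(\beta^1,\xi^1)$ of $P^\omega$ and $(\beta^2,\xi^2)$ of $P'$ with
\[
\E\Big[\frac1T\sum_z\kappa_z|[\beta^1-\beta^2]_z|^2+\sum|\xi^1-\xi^2|^2\Big]\le C\Xi,
\qquad\kappa_z:=1+|[\beta^1]_z|^2+|[\beta^2]_z|^2 .
\]
The shift moves each cell by at most $C\lambda\sqrt T\le1$. So the second derivatives of $V_i$ which occur in the difference of the two values of $Y$ are at most $C\kappa_z$. By the Cauchy--Schwarz inequality,
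\[
\Xi\le C\lambda\sqrt\Xi\,\max_z(\E\kappa_z)^{1/2},\qquad\E\kappa_z\le C(1+T\log s+T\Xi).
\]
For $T$ small this gives $\Xi\le C\lambda^2(1+T\log s)$. Finally, the entropy inequality for the event $\mathcal B_{j,x}$ gives $\pi_{j,x}(\omega')\log s\le\Xi+\log2$. We conclude because $s\ge1/T$.
\end{proof}

\section{Multiwell Rigidity at Positive Temperature}\label{s5}

Call $(j,x)$ an \emph{island} of $D$ if $x$ is an anchor at level $j$ and $D\cap Q(x,40s_j)\subset Q(x,s_j)$. Let $I_k(D)$ be the number of islands with $j<k$. Distinct islands of level $j$ are more than $40s_j$ apart, and the distance from $D$ lies in $[s_j,8s_j]$ on $\mathcal A_{j,x}$. So the annuli of all the islands are disjoint.

\begin{lem}\label{count}
Given $c,A>0$, there is $\theta>0$ such that, for $T$ small and all $k\le k_*$,
\[
\sum_{\emptyset\ne D\subset Q(x,1000s_k)}e^{-c|D|/T}\,\theta^{I_k(D)}\le s_k^{-A}.
\]
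\end{lem}

\begin{proof}
Put $D_{-1}=D$, and let $D_j\subset D_{j-1}$ be maximal with mutual distances greater than $s_j/4$. Every point of $D$ is within $s_j/2$ of $D_j$. If a point of $D_j$ has no other point of $D_j$ within $50s_j$, the first point of $D$ near it is an island of level $j$. Of the other points, at most half belong to $D_{j+1}$, which is $250s_j$-separated. Therefore $2|D_{j+1}|\le|D_j|+I_{j+1}-I_j$, and
\[
k+1\le n(D):=\sum_{j=0}^k|D_j|\le2|D|+I_k(D).
\]
If $e^{-c/2T}\le\theta^2$, the summand is at most $e^{-c/4T}e^{-c|D|/4T}\theta^{n(D)}$.

Consider nested grids of meshes $s_0,\dots,s_k$. A set with $n(D)=n$ meets at most $Cn$ of their cubes. These cubes form a forest of bounded degree with boundedly many possible roots, so there are at most $C^n$ choices. For each choice, the sum of $e^{-c|D|/4T}$ is at most $(1+e^{-c/4T})^{Cns_0^3}\le2^n$. The total is at most $e^{-c/4T}\sum_{n>k}(2C\theta)^n$. Choose $2C\theta\le\frac121000^{-A}$, and then $T$ small.
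\end{proof}

\begin{prop}\label{partition}
For $T$ small, $L\ge1/T$ and every $r$,
\[
(2\pi T)^{3/2}Z\,\E e^{Y_r}=\big(1+O(s_{k_*}^{-\nu})\big)\sum_{i=1}^\ell e^{h_iL^3}\int Z_{k_*,i}(F)\,dF .
\]
\end{prop}

\begin{proof}
Set $f_k=\min_i(g_{k,i}-h_i)$ and $\Delta_{k,i}=g_{k,i}-h_i-f_k\ge0$. Call the phase $i$ \emph{$k$-stable} if $\Delta_{k,i}\le s_k^{-3}\log s_k$. We prove by induction that \eqref{odds} holds at level $k<k_*$ for every $k$-stable phase. Assume this for the levels below some $k\le k_*$. We choose first $\theta$ small, then $\lambda$ large, and then $T$ small.

\textbf{Step 1.} \textit{Integration of the markers near $D$.}
Fix $p$ with $D\ne\emptyset$, and fix $q$ and $F$. By Lemma \ref{small}, the factors $\exp(w_{j,x})$ of $\rho_k$ which are missing from $H^p$ have product at most $e^{|D|}$. An island $(j,x)$ carries the factor
\[
1-a_x\le\one_{\mathcal B_{j,x}}+\one\big\{|\xi_j(z)|\le2s_j^{-4}\text{ for some }0<|z-x|\le20s_j\big\}.
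\]
We keep this factor for the family $\mathcal J$ of islands whose annulus lies in a $j$-stable phase. All the other factors $1-a_x$ are bounded by one.

The markers $\xi_j(z)$ with $\dist(z,D)\le20s_j$ enter neither $H^p$ nor the events $\mathcal B$ of the islands. Each of them enters at most one of the anchor factors $\sigma$ and of the indicators on the right. Integrating them removes the factors $\sigma$, and leaves at most $\prod_{\mathcal J}(\one_{\mathcal B_{j,x}}+\theta)$, because $C/s_j\le\theta$.

\textbf{Step 2.} \textit{The cost of surviving.}
Freeze the edges as in Proposition \ref{stability}. For an island $(j,x)$ in phase $i$, the terms of $H^p$ which involve the resampled set $M$ are exactly those of $H_{j,i}$. The annuli are disjoint. By successive conditioning and Lemma \ref{typical},
\[
\E_P\prod_{\mathcal J}(\one_{\mathcal B_{j,x}}+\theta)=\E_P\prod_{\mathcal J}(\pi_{j,x}+\theta)
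\le\E_P\prod_{\mathcal J}\big(2\theta+\one_{\{X_{j,x}\ge\lambda\}}\big).
\]
For $\mathcal J'\subset\mathcal J$, the function $X=(\sum_{\mathcal J'}X_{j,x}^2)^{1/2}$ is $1$-Lipschitz, and \eqref{stab2} gives $\E_PX^2\le C|\mathcal J'|+C\Sigma$. We use concentration and the inequality $(a-b)_+^2\ge a^2/2-b^2$. For $c'$ small and then $\lambda$ large,
\[
P(X^2\ge\lambda^2|\mathcal J'|)\le\exp\big(-c'(\tfrac12\lambda^2|\mathcal J'|-\E_PX^2)\big)\le\theta^{|\mathcal J'|}e^{\Sigma/2}.
\]
So the expectation of the product is at most $(3\theta)^{|\mathcal J|}e^{\Sigma/2}$.

An island outside $\mathcal J$ pays through its phase instead. By \eqref{g} it satisfies $\exp(-\Delta_{k,i}|\mathcal A_{j,x}|)\le1/s_j\le\theta$.

Let $D^+$ be the union of $D$ and of the annuli of all islands of levels below $k$. We combine these bounds with \eqref{peierls} and \eqref{stab1}, and integrate the frozen variables along a spanning forest of the frozen graph. This change of variables has unit Jacobian. We obtain
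\begin{equation}\label{weight}
\int|\rho_k|\,e^{-|\bar y|^2/2T}dy\,d\gamma\le
Ce^{-c|D|/T}(3\theta)^{I_k(D)}\,e^{-\sum|q|^2-(|F|-C)_+^2}
\exp\Big(-f_kL^3-\sum_{x\notin D^+}\Delta_{k,p(x)}\Big).
\end{equation}
The decay in $q$ comes from \eqref{peierls}. The decay in $F$, which is the average of $\E_P\beta$, comes from \eqref{peierls} and the unused half of $\Sigma$. The labels on $D$ determine $p$, and $q$ is supported in $D$. So for given $D$ the sum over $p$ and $q$ costs at most $C^{|D|}$.

\textbf{Step 3.} \textit{Conclusion.}
Let $k<k_*$ and let $i$ be $k$-stable. By the definition of $\Theta_x^+$, the number $e^{-(f_k+\Delta_{k,i})L^3}\E_{\mu_{k,i}}\Theta_x^+$ is the integral of $|\rho_k|$ over the configurations in $\mathcal I_x$ with $D\subset Q(x,s_k)$, outer label $i$, and $\beta=F_{k,i}+\nabla y+\zeta^q$. For each $q$ this fixes $F$. Also $D^+\subset Q(x,2s_k)$. By \eqref{weight} and Lemma \ref{count} with $A=N+200$,
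\[
\E_{\mu_{k,i}}\Theta_x^+\le Ce^{125s_k^3\Delta_{k,i}}s_k^{-A}\le s_k^{-N-2}.
\]
This closes the induction.

For $k=k_*$ we also integrate \eqref{weight} over $F$. The configurations with $D\ne\emptyset$ contribute at most $Ce^{-f_kL^3}s_k^{-A}$ in absolute value. Those with $D=\emptyset$ give the sum in the statement, which is at least $cs_k^{-36}e^{-f_kL^3}$ by \eqref{lower}. We conclude by Lemma \ref{mass}.
\end{proof}

The last ingredient is a deterministic estimate, in which the sizes of the defects replace the last term of \eqref{ARS}.

\begin{lem}\label{det}
Let $\beta$ be admissible and let $\mathcal Y=\sum_\Gamma(1+\diam\Gamma)^{10}\sum_{x\in\Gamma}(1+|[\beta]_x|^2)$, where $\Gamma$ runs over the components of $\mathcal D(\beta)$. There are $i$ and $F\in K_i$ with
\[
\sum_x|\beta(x)-F|^2\le C(\mathcal H(\beta)+\mathcal Y),\qquad L^3-n_i(\beta)\le C\mathcal Y .
\]
\end{lem}

\begin{proof}
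If some component has diameter at least $L/10$, then $\mathcal Y\ge cL^3$ and any $F\in K$ works. Otherwise choose $x_\Gamma\in\Gamma$ and set $Q_\Gamma=Q(x_\Gamma,\diam\Gamma+2)$.

The gradient of $x\mapsto\one_{\mathcal N_i}([\beta]_x)$ lives on edges which touch $\mathcal D$. A face touches at most one component. So the part of this gradient which touches $\Gamma$ is curl-free, and it is the gradient of a function supported in $Q_\Gamma$. It follows that all cells outside $\bigcup Q_\Gamma$ lie in the same $\mathcal N_i$. This gives the second inequality.

Let $\zeta^\Gamma$ be given by \eqref{slip} for the restriction of $\curl\beta$ to $\Gamma$, and let $\zeta=\sum\zeta^\Gamma$. The points $x_\Gamma$ are distinct, so $\sum_{Q_\Gamma\ni z}(1+\diam\Gamma)^{-4}\le C$ for each $z$. The Cauchy--Schwarz inequality gives $\sum|\zeta|^2\le C\mathcal Y$. The field $\beta-\zeta$ is curl-free, and $\sum\dist^2([\beta-\zeta]_x,K_i)\le C(\mathcal H+\mathcal Y)$. Apply Theorem \ref{FJM} on a period cube.
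\end{proof}

We can now state and prove the main result.

\begin{thm}\label{main}
Let $V$ be invariant and satisfy \eqref{V}, and let $h_0>0$ and $\nu\ge50$. There are $T_0,C>0$ such that the following holds for all $T\le T_0$, $|h|\le h_0$ and $L\ge1/T$.
\begin{itemize}
\item[(i)] The strain is close to one matrix of $K$:
\[
\E\Big[\min_{F\in K}\frac1{L^3}\sum_x|\beta(x)-F|^2\Big]\le CT,\qquad\max_{x,z}\E|\beta(x)-\beta(z)|^2\le CT .
\]
\item[(ii)] One phase fills the crystal: $\E[1-L^{-3}\max_in_i]\le CT^{\nu-10}$.
\item[(iii)] For every $r\ge0$, a given site belongs to a component of $\mathcal D(\beta)$ of diameter at least $r$ with probability at most $C(r+1/T)^{-\nu}$.
\end{itemize}
\end{thm}

\begin{proof}
Compare the construction for a given $r\le L$ with the one for $r=\infty$, where $Y_r=0$. The components which enter $\Theta_x$ and $\Theta_x^+$ at level $k$ have diameter at most $2s_k$. By induction, the functions $w^i_{k,x}$ of the two constructions agree as long as $2s_k<r$. Jensen's inequality, Proposition \ref{partition} and Lemma \ref{small} give
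\[
\E Y_r\le\log\E e^{Y_r}\le2L^3\sum_{2s_k\ge r}s_k^{-\nu}+Cs_{k_*}^{-\nu}\le CL^3(r+1/T)^{-\nu}.
\]
By translation invariance this proves (iii). It also gives
\[
\E\mathcal Y\le C\sum_{r\ge0}(1+r)^9\,\E Y_r\le CL^3T^{\nu-10},
\]
and (ii) follows from Lemma \ref{det}.

By Proposition \ref{partition}, \eqref{rough} and \eqref{lower}, we have $|\log Z-\frac32L^3\log T|\le CL^3$. We use this at the temperatures $T$ and $2T$, after halving $T_0$:
\[
\frac{\E\mathcal H}{2T}\le\log\E e^{\mathcal H/2T}=\log\frac{Z(2T)}{Z(T)}\le CL^3 .
\]
Lemma \ref{det} now gives the first bound in (i). The average $\bar\beta$ is the best constant approximation of $\beta$, so translation invariance yields $\E|\beta(x)-\bar\beta|^2\le CT$ for every $x$. The second bound follows.
\end{proof}

\section{A first-order solid-solid phase transition}

The functions $h\mapsto L^{-3}\log Z$ are convex and $1$-Lipschitz, and their derivative is the mean volume fraction of the first phase. For fixed small $T$ they are bounded uniformly in $L$, so they converge along subsequences.

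\begin{thm}\label{transition}
Let $\ell\ge2$. There are $h_0,T_0,C>0$ with the following property. If $T\le T_0$ and $\mathsf p$ is a limit of $L^{-3}\log Z$ on $[-h_0,h_0]$ along a sequence $L\to\infty$, then there is $h_c\in(-h_0,h_0)$ with
\[
\mathsf p'(h_c-)\le CT,\qquad\mathsf p'(h_c+)\ge1-CT .
\]
\end{thm}

\begin{proof}
By Proposition \ref{partition} and \eqref{rough}--\eqref{lower},
\[
\big|\mathsf p(h)-\tfrac32\log T-\max\{h,0\}\big|\le C_*,
\]
with $C_*$ independent of $h_0$. Take $h_0=8C_*$. The mean slope of $\mathsf p$ is then at most $1/4$ on $[-h_0,0]$ and at least $3/4$ on $[0,h_0]$.

Where $\mathsf p$ is differentiable, the exponential Chebyshev inequality shows that $n_1/L^3\to\mathsf p'(h)$ in probability. Theorem \ref{main}(ii) then forces $\min\{\mathsf p'(h),1-\mathsf p'(h)\}\le CT$. So the monotone function $\mathsf p'$ must jump across the interval $(CT,1-CT)$.
\end{proof}

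\appendix
\section{}

\begin{proof}[Proof of Lemma \ref{convex}]
Let $f=V+\alpha\Det$. At $F\in K_i$ the form $D^2V$ is nonnegative, and its kernel consists of the matrices $AF$ with $A$ skew. On this kernel $D^2\Det[AF,AF]=|A|^2\det F$. So $D^2f>0$ on $K_i$ for small $\alpha$. For a rotation $R\ne I$,
\[
f(RF)-f(F)-Df(F)(RF-F)=\alpha\det F\ \mathrm{tr}(I-R)>0 .
\]
By compactness, there is a compact invariant neighbourhood $\mathcal N$ of $K_i$ on which $f$ lies above its tangent planes with a quadratic gap. The same holds for $f_\epsilon(b)=f(b)-\epsilon(1+|b|^2)^2$ if $\epsilon$ is small.

On the convex hull $\mathcal K$ of $K_i$, the singular values of $FU_i^{-1}$ are at most one. Hence $\Det<\det U_i$ on $\mathcal K\setminus K_i$. Choose $t<\alpha\det U_i$ such that $\alpha\Det<t$ on $\mathcal K\setminus\mathrm{int}\,\mathcal N$, and then $\epsilon>0$ so small that $f_\epsilon>t$ on $K_i$. Let $\phi$ be the supremum of $t$ and of the tangent planes of $f_\epsilon$ at the points of $\mathcal N$. This function is convex, Lipschitz and invariant. It is at least $f_\epsilon$ on $\mathcal N$, and it equals $f_\epsilon$ near $K_i$.

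Mollify $\phi$ radially, and glue the result to $\phi$ by an invariant cutoff which equals one near $K_i$ and is supported in the interior of $\{\phi=f_\epsilon\}\cap\mathcal N$. For a small mollification radius we obtain a convex $C^2$ function $\tilde\phi\ge\phi$, with bounded and uniformly continuous Hessian. The function
\[
\tilde V(b):=\tilde\phi(b)+\epsilon(1+|b|^2)^2-\alpha\Det b
\]
equals $V$ near $K_i$ and has quartic growth. For some $\delta>0$ it is positive on the $3\delta$-neighbourhood of $\mathcal K$, except on $K_i$. Finally, let $V_i$ be $\tilde V$ plus a large multiple of the radial mollification, at radius $\delta/2$, of the convex function $(\dist(\cdot,\mathcal K)-\delta)_+$. Then $V_i>0$ outside $K_i$, and all the stated properties follow.
\end{proof}

\end{document}
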